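\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm,latexsym}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{Th}{Theorem}
\newtheorem{Prop}{Proposition}
\newtheorem{Lm}{Lemma}
\newtheorem{Rm}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\Nw}{\mathcal{N}}
\newcommand{\tW}{\widetilde W}
\newcommand{\tV}{\widetilde V}
\newcommand{\pf}[1]{\medskip\noindent{\bf #1}}
\newcommand{\fin}{\hfill$\Box$\medskip}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Strong Unique Continuation for Magnetic Schr\"odinger Operators with Critical Fields}
\author{Claude}
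\date{Autonomous unpublished manuscript}
\maketitle

{\bf Abstract :} {\it We study Schr\"odinger operators in dimension $n\ge3$ whose magnetic field and electric potential lie in the critical space $L^{n/2}$. We prove that strong unique continuation holds for all such operators if and only if $n\le 8$. The positive part covers unitary connections of any rank. It follows from an extension to all dimensions of Wolff's theorem on critical gradient potentials, which holds in the Sobolev scale $\dot H^{n/q-1,q}$ exactly for $q\le4$. Our counterexamples are scalar and have real potentials. They also disprove, for $n\ge 5$, a conjecture of Garrigue on zeros of infinite order.}

\tableofcontents

\section{Introduction}

This paper is concerned with unique continuation for elliptic equations whose lower order terms have scale invariant integrability. A function $u$ \emph{vanishes to infinite order} at $x_0$ if $\int_{B_r(x_0)}|u|^2=O(r^N)$ as $r\to0$, for every $N$. An equation or inequality on a connected open set $\Omega\subset\R^n$ has the \emph{strong unique continuation property} (SUCP) if no solution other than $0$ vanishes to infinite order at a point of $\Omega$. Throughout, $n\ge3$.

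In \cite{JK}, Jerison and Kenig established the SUCP for
\be\label{JK}
|\Delta u|\le V|u|,\qquad V\in L^{n/2}_{loc}.
\ee
The question is more delicate in the presence of a first order term,
\be\label{ineq}
|\Delta u|\le W|\nabla u|+V|u|,\qquad W\in L^n_{loc},\quad V\in L^{n/2}_{loc}.
\ee
Wolff \cite{Wo2} proved unique continuation from open sets for \eqref{ineq} in every dimension. For the SUCP he found that the dimension matters.

\begin{Th}[Wolff \cite{Wo1,Wo3}]\label{wolff}
The inequality $|\Delta u|\le W|\nabla u|$ has the SUCP for every $W\in L^n_{loc}$ if $n=3,4$. For $n\ge5$ the SUCP fails for some $W\in L^n_{loc}$.\hfill$\Box$
\end{Th}

Koch and Tataru \cite{KT} recovered the SUCP in all dimensions, and for Lipschitz metrics, under an extra condition of $\ell^1$ type on the $L^n$ norms of $W$ over the dyadic annuli centered at $x_0$.

First order terms arise naturally in the magnetic Schr\"odinger equation
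\be\label{mag}
(\nabla-iA)^2u=Vu,\qquad u\colon\Omega\to\C^m,
\ee
where $A_1,\dots,A_n$ are Hermitian matrices. The gauge invariant datum here is the magnetic field, or curvature,
\[
(F_A)_{jk}=\p_jA_k-\p_kA_j-i[A_j,A_k].
\]
It scales like $V$, so the counterpart of the hypothesis in \eqref{JK} is $F_A,V\in L^{n/2}_{loc}$. The SUCP for \eqref{mag} was obtained by Kurata \cite{Ku} under Kato type conditions on $|x-x_0|^2|F_A|^2$, on $V$ and on its radial derivative. Potentials with a strong singularity at one point are treated in \cite{AZ,FFT,YZZ}. Garrigue \cite{Ga} proved the SUCP for many-body Pauli operators with subcritical potentials. He conjectured that in every dimension $n\ge3$ it suffices to have
\be\label{conj}
A\in L^n_{loc},\qquad \dv A,\ V\in L^{n/2}_{loc},
\ee
with the interaction and Zeeman terms also in $L^{n/2}_{loc}$.

For $n\ge5$ none of these results decides the case $F_A,V\in L^{n/2}_{loc}$. In a Coulomb gauge one has $A\in W^{1,n/2}$, which places the dyadic $L^n$ norms of $A$ only in $\ell^{n/2}$, out of reach of \cite{KT}. On the other side, Theorem \ref{wolff} provides neither a Hermitian $A$ nor a bound on its derivatives.

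Our aim is to settle this case. The answer changes between dimensions $8$ and $9$.

\begin{Th}\label{main}
\begin{itemize}
\item[(i)] Let $3\le n\le8$ and $m\ge1$. Let $A\in L^n_{loc}(\Omega)$ be Hermitian with $F_A\in L^{n/2}_{loc}(\Omega)$, and let $V\in L^{n/2}_{loc}(\Omega,\C^{m\times m})$. Then \eqref{mag} has the SUCP for weak solutions $u\in H^1_{loc}(\Omega,\C^m)$.
\item[(ii)] Let $n\ge9$ and $m=1$. There are real, compactly supported $A\in W^{1,n/2}(\R^n,\R^n)$ and $V\in L^{n/2}(\R^n)$, of arbitrarily small norm, for which \eqref{mag} has a nonzero solution $u\in C^\infty(\R^n)$ vanishing to infinite order at $0$.\hfill$\Box$
\end{itemize}
\end{Th}

Part (i) comes from a sharp result for \eqref{ineq}. By a solution of \eqref{ineq} we mean $u\in H^1_{loc}(\Omega,\C^m)$ with $\Delta u\in L^1_{loc}$ which satisfies the inequality a.e. We write $I_\alpha=(-\Delta)^{-\alpha/2}$ for the Riesz potential.

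\begin{Th}\label{drift}
Let $n\ge5$ and $1<q<n$.
\begin{itemize}
\item[(i)] Let $q\le4$ and $V\in L^{n/2}_{loc}(\Omega)$. Suppose that near each point of $\Omega$ we have $W\le I_{n/q-1}\,g$ for some $0\le g\in L^q(\R^n)$. Then \eqref{ineq} has the SUCP.
\item[(ii)] For $q>4$ the statement in (i) is false.\hfill$\Box$
\end{itemize}
\end{Th}

\begin{Rm}
The spaces $I_{n/q-1}L^q=\dot H^{n/q-1,q}$ increase with $q$, lie in $L^n$, and scale like $L^n$. The single condition $q\le 4$ accounts for both thresholds: $q=n$ gives Wolff's $n\le4$, and $q=n/2$ gives $n\le8$.\hfill$\Box$
\end{Rm}

\begin{Rm}
The example for Theorem \ref{main}(ii) is constructed for every $n\ge5$ and satisfies \eqref{conj}; see Theorem \ref{example}. Thus the conjecture of \cite{Ga}, as far as it concerns zeros of infinite order, fails for $n\ge5$, already for one particle and no Zeeman term. We make no claim about its other half, on zero sets of positive measure.\hfill$\Box$
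\end{Rm}

For the positive results we pass to Uhlenbeck's Coulomb gauge \cite{Uh} and absorb the lower order terms in weighted estimates. Following Jerison \cite{Je}, these rest on Sogge's bounds for spherical harmonics. We use cylindrical versions of the norms of Haberman and Tataru \cite{HT,Ha}. The strategy of working on short intervals of $\log|x|$ and varying the exponent of the weight is Wolff's \cite{Wo1,Wo2}. The new estimate is Lemma \ref{cluster}. It shows that a potential in $\dot H^{n/4-1,4}$ acts on spherical harmonics, in any dimension, as an $L^4$ potential does in dimension $4$.

As in \cite{Wo3}, the counterexample raises the order of vanishing by one on each of a sequence of annuli, by a perturbation living on a thin set. We need this perturbation to be self-adjoint and to have controlled derivatives. We obtain it from the heat equation, which appears as a limit of the Laplace equation at large angular momentum.

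\section{Vanishing Test for \eqref{ineq} on the Unit Ball}\label{sec:test}

In this section
\[
q=\min(n,4),\qquad \alpha=\frac nq-1,\qquad \gamma=\frac12-\frac1q,\qquad p=\frac{2n}{n-2}.
\]
Note that $0<\gamma\le1/q$. Implicit constants depend only on $n$. We assume that
\be\label{major}
0\le W\le I_\alpha g,\qquad 0\le g\in L^q(\R^n),
\ee
where $I_0$ is the identity. Then $W\in L^n$ by the Hardy--Littlewood--Sobolev inequality. Write $x=e^{-t}\omega$ with $t\in\R$ and $\omega\in S:=S^{n-1}$, and set
\[
\tW=|x|W,\qquad \tV=|x|^2V,\qquad G=|x|^{n/q}g .
\]
The norms of these functions in $L^n$, $L^{n/2}$ and $L^q$ of the cylinder $\R\times S$ equal those of $W$, $V$ and $g$. Let $a\in L^q(\R)$ be the Hardy--Littlewood maximal function of $t\mapsto\|G(t,\cdot)\|_{L^q(S)}$.

\begin{Th}\label{test}
There is $\delta=\delta(n)>0$ with the following property. Let $u$ solve \eqref{ineq} in $B_1$ and vanish to infinite order at $0$. If \eqref{major} holds and
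\be\label{small}
\|W\|_{L^n(B_1)}+\|V\|_{L^{n/2}(B_1)}+\int_0^\infty a^q\,dt\le\delta,
\ee
then $u=0$ in $B_{e^{-2}}$.\hfill$\Box$
\end{Th}

The proof occupies the next three subsections.

\subsection{An Estimate for Spectral Clusters}

\begin{Lm}\label{cluster}
Let $1\le\nu\le\tau$, and let $f$ be a sum of at most $3\nu$ spherical harmonics of distinct degrees $\le2\tau$. Then
\begin{align}
\|f\|_{L^p(S)}^2&\lesssim\tau^{1-2/n}\,\nu\,\|f\|_{L^2(S)}^2,\label{cl1}\\
\int_S\tW(t,\omega)|f(\omega)|^2\,d\omega&\lesssim a(t)\,\tau^{\gamma}\nu^{1/2}\,\|f\|^2_{L^2(S)}\qquad\text{for a.e. }t.\label{cl2}
\end{align}
\end{Lm}

\pf{Proof of Lemma \ref{cluster}.} Normalize $\|f\|_2=1$. The bounds \eqref{sogge} of Appendix \ref{app:known} and the Cauchy--Schwarz inequality give \eqref{cl1}. They also give, for every geodesic ball of radius $r$,
\be\label{cap}
\int_{B(\omega,r)}|f|^2\lesssim\nu r.
\ee

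If $n=3,4$, the left side of \eqref{cl2} is at most $a(t)\|f\|^2_{2n/(n-1)}\le a(t)\|f\|_2\|f\|_p$, and \eqref{cl1} applies. From now on $n\ge5$, so that $q=4$, $\gamma=1/4$ and $\alpha=n/4-1>0$.

\pf{Step 1.} In cylindrical coordinates, \eqref{major} bounds $\tW$ by a constant times the integral of $G(t',\omega')\,dt'd\omega'$ against the kernel
\[
|x|\,|x'|^{3n/4}\,|x-x'|^{-1-3n/4},\qquad x'=e^{-t'}\omega'.
\]
For $|t-t'|\le1$ this kernel is comparable to $(|t-t'|+\dist(\omega,\omega'))^{\alpha-n}$. For $|t-t'|\ge1$ it is $O(e^{-|t-t'|})$. Hence it is dominated by a multiple of
\[
\sum_{r=4,2,1,\frac12,\dots}r^{\alpha-n}\,e^{-|t-t'|/r}\,\mathbf 1_{\dist(\omega,\omega')\le r}.
\]
Put $H_r(\omega')=r^{1-n}\int_{B(\omega',r)}|f|^2$. Convolution with $r^{-1}e^{-|t|/r}$ is controlled by the maximal function, so H\"older's inequality on $S$ yields
\be\label{sumr}
\int_S\tW(t,\cdot)|f|^2\lesssim a(t)\sum_r r^\alpha\|H_r\|_{4/3}.
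\ee

\pf{Step 2.} Averaging over balls is bounded on each Lebesgue space of $S$. Thus \eqref{cl1} and \eqref{cap} give
\[
\|H_r\|_1\lesssim1,\qquad\|H_r\|_{n/(n-2)}\lesssim\tau^{1-2/n}\nu,\qquad\|H_r\|_\infty\lesssim\nu r^{2-n}.
\]
Let $r_0=(\tau\nu)^{-1/2}$. Interpolating the first and third bounds, we get
\[
r^\alpha\|H_r\|_{4/3}\lesssim\nu^{1/4}r^{-1/2}=\tau^{1/4}\nu^{1/2}(r/r_0)^{-1/2}.
\]
We use this for $r\ge r_0$. For $r<r_0$ and $n\le8$, we interpolate the first two bounds, with weight $n/8$ on the second:
\[
r^\alpha\|H_r\|_{4/3}\lesssim r^\alpha\tau^{(n-2)/8}\nu^{n/8}=\tau^{1/4}\nu^{1/2}(r/r_0)^{\alpha}.
\]
For $r<r_0$ and $n>8$, we interpolate the last two, with weight $\frac{3n}{4(n-2)}$ on the middle one:
\[
r^\alpha\|H_r\|_{4/3}\lesssim\tau^{3/4}\nu\,r=\tau^{1/4}\nu^{1/2}(r/r_0).
\]
Summing these geometric series in \eqref{sumr} proves \eqref{cl2}.\fin

\subsection{Absorption of the Potentials}

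Let $\Lambda=\big(-\Delta_S+\frac{(n-2)^2}4\big)^{1/2}$. It acts on harmonics of degree $j$ as multiplication by $j+\frac{n-2}2$; we denote its spectrum by $\Sigma$. For $\tau\ge n$ set
\[
v_\tau=e^{\tau t}|x|^{(n-2)/2}u,\qquad P_\tau=(\p_t-\tau)^2-\Lambda^2 .
\]
Then $P_\tau v_\tau=e^{\tau t}|x|^{(n+2)/2}\Delta u$. With $\nabla$ now the gradient on the cylinder, \eqref{ineq} implies
\be\label{cyl}
|P_\tau v_\tau|\le\tW\big(|\nabla v_\tau|+2\tau|v_\tau|\big)+\tV|v_\tau|\qquad\text{for }t>0.
\ee

For $w$ on the cylinder, let $\hat w(\xi,\lambda)\in L^2(S)$ be the Fourier transform in $t$ of its component in the eigenspace $\Lambda=\lambda$. Given $1\le\mu\le\tau$, put
\[
d=|\xi|+|\lambda-\tau|,\qquad M=(\tau+d)(\mu+d),\qquad\|w\|_X^2=\sum_{\lambda\in\Sigma}\int_\R M\,\|\hat w(\xi,\lambda)\|_2^2\,d\xi .
\]
As a set, $X=H^1(\R\times S)$. The dual norm $\|\cdot\|_{X^*}$ has weight $M^{-1}$.

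\begin{Lm}\label{bilinear}
We have $\|w\|_{L^p}\lesssim\|w\|_X$. Moreover, for every interval $I$ and all $w,\phi\in X$,
\begin{multline*}
\int_{I\times S}\Big(\tW(|\nabla w|+\tau|w|)+\tV|w|\Big)|\phi|\\
\lesssim\Big[\Big(\frac\tau\mu\int_Ia^q\Big)^{1/q}+\|\tW\|_{L^n(I\times S)}+\|\tV\|_{L^{n/2}(I\times S)}\Big]\|w\|_X\|\phi\|_X .
\end{multline*}
\end{Lm}

\pf{Proof of Lemma \ref{bilinear}.} Let $\nu$ run through those of the numbers $\mu,2\mu,4\mu,\dots$ that are $\le\tau$. Let $w_\mu$ be the part of $w$ with $d\le\mu$, and for $\nu>\mu$ let $w_\nu$ be the part with $\nu/2<d\le\nu$. Set $w_{lo}=\sum_\nu w_\nu$ and $w_{hi}=w-w_{lo}$. Since $d>\tau/2$ on the spectrum of $w_{hi}$, we have
\be\label{pieces}
\tau\nu\|w_\nu\|_2^2\lesssim\|w\|_X^2,\qquad\|\nabla w_{hi}\|_2+\tau\|w_{hi}\|_2\lesssim\|w\|_X .
\ee
Lemma \ref{cluster} applies to $w_\nu(t,\cdot)$ for each $t$. Bernstein's inequality in $t$ gives $\|w_\nu\|_{L^b_tL^2_\omega}\lesssim\nu^{1/2-1/b}\|w_\nu\|_2$ for $b\ge2$.

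Taking $b=p$ and using \eqref{cl1}, we find
\[
\|w_\nu\|_p^2\lesssim\tau^{1-2/n}\nu^{1+2/n}\|w_\nu\|_2^2\lesssim(\nu/\tau)^{2/n}\|w\|_X^2 .
\]
We sum over $\nu\le\tau$ and apply Sobolev's inequality to $w_{hi}$. This proves $\|w\|_p\lesssim\|w\|_X$, and with it the bound for the term containing $\tV$.

Taking $b=2q/(q-1)$ and using \eqref{cl2}, we find
\[
\tau\int_{I\times S}\tW|w_\nu|^2\lesssim\|a\|_{L^q(I)}\,\tau^{1+\gamma}\nu^{1/2+1/q}\|w_\nu\|_2^2\lesssim\|a\|_{L^q(I)}(\tau/\nu)^\gamma\|w\|_X^2 .
\]
We sum the square roots over $\nu\ge\mu$. Because $0<\gamma\le1/q$, the result is
\be\label{lowlow}
\tau\int_{I\times S}\tW|w_{lo}|^2\lesssim\Big(\frac\tau\mu\int_Ia^q\Big)^{1/q}\|w\|_X^2 .
\ee

Let $D$ be multiplication by $\tau$, or $\p_t$, or one of the rotation fields $\omega_j\p_k-\omega_k\p_j$. Then $|\nabla w|+\tau|w|\lesssim\sum_D|Dw|$. Each $D$ commutes with our decomposition, and $\|Dw_{lo}\|_X\lesssim\tau\|w\|_X$. The term $\int\tW|Dw_{lo}||\phi_{lo}|$ is therefore handled by the Cauchy--Schwarz inequality and \eqref{lowlow}, applied to $\tau^{-1}Dw_{lo}$ and to $\phi$. The remaining terms are at most
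\[
\|\tW\|_{L^n(I\times S)}\big(\|Dw_{hi}\|_2\|\phi\|_p+\|Dw_{lo}\|_p\|\phi_{hi}\|_2\big)\lesssim\|\tW\|_{L^n(I\times S)}\|w\|_X\|\phi\|_X ,
\]
by \eqref{pieces} and the $L^p$ bound.\fin

\begin{Prop}\label{local}
There is $\eps_0=\eps_0(n)\in(0,1)$ with the following property. Let $u$ solve \eqref{ineq} in $B_1$, and let \eqref{small} hold with $\delta\le\eps_0$. Let $\tau\ge n$ and $1\le\mu\le\tau$, and let $I\subset(0,\infty)$ be an open interval with $\frac\tau\mu\int_Ia^q\le\eps_0$. Assume that
\[
\text{(a)}\quad|I|\le4/\mu,\qquad\text{or}\qquad\text{(b)}\quad\mu=1\ \text{ and }\ \dist(\tau,\Sigma)\ge1/4 .
\]
Then for every $0\le\chi\in C_c^\infty(I)$,
\be\label{loc}
\|\chi v_\tau\|_2\lesssim\mu^{-1}\|\chi'v_\tau\|_2+\mu^{-2}\|\chi''v_\tau\|_2 .
\ee
\end{Prop}

\pf{Proof of Proposition \ref{local}.}

\pf{Step 1.} We show that
\be\label{free}
\|w\|_X\lesssim\|P_\tau w\|_{X^*}\qquad\text{for $w\in X$ supported in $I\times S$.}
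\ee
It suffices to treat one eigenspace $\Lambda=\lambda$. The symbol $(i\xi-\tau-\lambda)(i\xi-\tau+\lambda)$ of $P_\tau$ has modulus comparable to $(\tau+d)d$. This is comparable to $M$ in case (b), and also in case (a) when $|\lambda-\tau|\ge\mu$.

There remains case (a) with $|\lambda-\tau|<\mu$. Here the symbol of $P_{\tau+2\mu}$ has modulus comparable to $M$. Let $t_0$ be the center of $I$. Since $M(\xi+\xi')\le(1+|\xi'|/\mu)^2M(\xi)$, multiplication by $\psi(\mu(t-t_0))$ is uniformly bounded on $X$ and on $X^*$ for each fixed $\psi\in C_c^\infty(\R)$. On $I$ the functions $e^{\pm2\mu(t-t_0)}$ are of this form. Hence
\[
\|w\|_X\lesssim\|e^{2\mu(t-t_0)}w\|_X\lesssim\|P_{\tau+2\mu}(e^{2\mu(t-t_0)}w)\|_{X^*}=\|e^{2\mu(t-t_0)}P_\tau w\|_{X^*}\lesssim\|P_\tau w\|_{X^*}.
\]

\pf{Step 2.} Take $w=\chi v_\tau\in X$. Then
\[
P_\tau w=\chi P_\tau v_\tau+2(\p_t-\tau)(\chi'v_\tau)-\chi''v_\tau ,
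\]
and by \eqref{cyl},
\[
|\chi P_\tau v_\tau|\le\tW(|\nabla w|+2\tau|w|)+\tV|w|+\tW|\chi'v_\tau| .
\]
Lemma \ref{bilinear} and H\"older's inequality give $\|\chi P_\tau v_\tau\|_{X^*}\lesssim\eps_0^{1/q}\|w\|_X+\|\chi'v_\tau\|_2$. We also have $(\xi^2+\tau^2)/M\le\tau/\mu$ and $M\ge\tau\mu$. Thus \eqref{free} yields
\[
\|w\|_X\lesssim\eps_0^{1/q}\|w\|_X+(\tau/\mu)^{1/2}\|\chi'v_\tau\|_2+(\tau\mu)^{-1/2}\|\chi''v_\tau\|_2 .
\]
For small $\eps_0$ the first term on the right is absorbed. As $\|w\|_X\gtrsim(\tau\mu)^{1/2}\|w\|_2$, we obtain \eqref{loc}.\fin

\subsection{Conclusion of the Vanishing Test}

\pf{Proof of Theorem \ref{test}.} Let $\delta\le\eps_0/2$, and suppose that $u$ does not vanish identically in $B_{e^{-2}}$, which corresponds to $t>2$. Since $u$ vanishes to infinite order, $v_\tau\in L^2((0,\infty)\times S)$ for every $\tau$. Let $\pi_\tau$ be the probability measure on $(0,\infty)$ with density proportional to
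\[
\|v_\tau(t,\cdot)\|_2^2=e^{2\tau t}\|v_0(t,\cdot)\|_2^2 .
\]
By our supposition, $\pi_\tau((0,2))\to0$ as $\tau\to\infty$. We let $T$ be large and consider $\tau\in[T,2T]$.

For $t\ge2$, let $\rho(t)$ be the largest $\ell\in(0,1]$ with
\be\label{rho}
2T\ell\int_{t-2\ell}^{t+2\ell}a^q\le\eps_0,
\ee
and put $I(t)=(t-2\rho(t),t+2\rho(t))$. We have $\rho(t)\ge1/T$ because $2\delta\le\eps_0$. If $\rho(t)<1$, equality holds in \eqref{rho} for $\ell=\rho(t)$.

Choose also $0=s_0<s_1<\dots<s_N<s_{N+1}=\infty$ with
\[
2T\int_{s_i}^{s_{i+1}}a^q\le\eps_0,\qquad N\le2T\delta/\eps_0,
\]
and let $E=\bigcup_{i=0}^N[s_i-1,s_i+1]$.

\pf{Claim 1.} {\it There is $c_0=c_0(n)\in(0,1)$ such that, for $\tau\in[T,2T]$,}
\begin{align}
\pi_\tau\big(\{t':|t'-t|\ge\rho(t)\}\big)&\ge c_0\qquad\text{for all }t\ge2,\label{spread}\\
\pi_\tau(E)&\ge c_0\qquad\text{if }\dist(\tau,\Sigma)\ge1/4.\label{mass}
\end{align}

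\pf{Proof of Claim 1.} Apply Proposition \ref{local}(a) on $I(t)$, with $\mu=1/\rho(t)$ and a standard cutoff equal to $1$ on $[t-\rho(t),t+\rho(t)]$. It bounds the $\pi_\tau$-measure of this interval by a constant times that of its complement. This is \eqref{spread}.

Next apply Proposition \ref{local}(b) on each $(s_i,s_{i+1})$ of length greater than $2$. We use a cutoff with $|\chi'|+|\chi''|\lesssim1$ which equals $1$ at distance $\ge1$ from the endpoints. On the unbounded interval we truncate at $t=R$ and let $R\to\infty$, using $v_\tau\in L^2$. Squaring \eqref{loc} and summing over $i$ gives $1-\pi_\tau(E)\lesssim\pi_\tau(E)$, which is \eqref{mass}.\fin

\pf{Claim 2.} {\it There is an increasing function $\Phi$ with $0\le\Phi\le2+8T\delta/\eps_0$ such that}
\be\label{Phi}
(t-t')\big(\Phi(t)-\Phi(t')\big)\ge\tfrac1{81}\qquad\text{if }t\in E,\ t\ge2,\ |t'-t|\ge\rho(t).
\ee

\pf{Proof of Claim 2.} We select points $t_1,t_2,\dots$ one at a time. Call $t\ge2$ eligible if $\rho(t)<1$ and $I(t)$ is disjoint from the intervals $I(t_j)$ already selected. At each step we take an eligible $t_j$ for which $\rho_j:=\rho(t_j)$ is at most twice the infimum of $\rho$ over the eligible points. Equality in \eqref{rho} and disjointness give $\sum1/\rho_j\le2T\delta/\eps_0$, so the process stops.

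If $\rho(t)<1$, let $j$ be the first index with $I(t)\cap I(t_j)\ne\emptyset$. Then $t$ was eligible at step $j$, and so
\be\label{near}
\rho_j\le2\rho(t),\qquad|t-t_j|\le6\rho(t).
\ee
We now add the pairs $(s_i,1)$, $0\le i\le N$, to the list $(t_j,\rho_j)$. Every $t\in E$ with $t\ge2$ then satisfies \eqref{near} for some $j$, and $\sum1/\rho_j\le1+4T\delta/\eps_0$. Set
\[
\Phi(t)=\sum_j\int_{-\infty}^t\frac{d\sigma}{(\rho_j+|\sigma-t_j|)^2}.
\]
Then $0\le\Phi\le2\sum1/\rho_j$. If $t$ satisfies \eqref{near}, then $\Phi'\ge(9\rho(t))^{-2}$ on $[t-\rho(t),t+\rho(t)]$, and \eqref{Phi} follows.\fin

\pf{End of the proof of Theorem \ref{test}.} Differentiating the normalized density gives
\[
\frac d{d\tau}\int\Phi\,d\pi_\tau=\iint(t-t')\big(\Phi(t)-\Phi(t')\big)\,d\pi_\tau(t)\,d\pi_\tau(t'),
\]
and the integrand is nonnegative. Let $T$ be an integer so large that $\pi_\tau((0,2))\le c_0/2$ for $\tau\ge T$. By \eqref{spread}, \eqref{mass} and \eqref{Phi}, the derivative is at least $c_0^2/162$ whenever $\dist(\tau,\Sigma)\ge1/4$. These values of $\tau$ fill half of $[T,2T]$. Integrating, we get
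\[
\frac{c_0^2}{324}\,T\le2+\frac{8\delta}{\eps_0}\,T .
\]
If $\delta=\eps_0c_0^2/4000$, this is false for large $T$.\fin

\section{The Proof of Theorems \ref{main}(i) and \ref{drift}(i)}

Call $W$ \emph{admissible} if near each point of $\Omega$ it has a majorant as in \eqref{major}. For $n=3,4$ this just means $W\in L^n_{loc}$.

\pf{Step 1. The SUCP holds for admissible $W$.} Let $Z$ be the set of points at which a solution $u$ of \eqref{ineq} vanishes to infinite order. Fix $x_*\in\Omega$ and a function $g$ for which \eqref{major} holds near $x_*$. Let $a_{x_0}$ be the function $a$ built from $g(x_0+\cdot)$.

Translations are continuous on $L^q$, and the maximal operator is sublinear and bounded. Hence $x_0\mapsto a_{x_0}\in L^q(\R)$ is continuous, and $\int_{t_*}^\infty a_{x_0}^q\to0$ as $t_*\to\infty$, uniformly for $x_0$ near $x_*$. A dilation acts on $a$ by translation. So there is one radius $R>0$ such that, for all $x_0$ near $x_*$, condition \eqref{small} holds after rescaling $B_R(x_0)$ to $B_1$.

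By Theorem \ref{test}, $u=0$ on $B_{e^{-2}R}(x_0)$ for all $x_0\in Z$ near $x_*$. Thus $Z$ is open and closed in $\Omega$, and $u=0$ if $Z\ne\emptyset$.

\pf{Step 2. Proof of Theorem \ref{drift}(i).} Let $n\ge5$ and $1<q\le4$. Then
\[
I_{n/q-1}\,g=I_{n/4-1}\big(I_{n/q-n/4}\,g\big),
\]
and $I_{n/q-n/4}$ maps $L^q$ to $L^4$. So $W$ is admissible and Step 1 applies.

\pf{Step 3. Proof of Theorem \ref{main}(i).} Let $B\Subset\Omega$ be a ball on which $\|F_A\|_{n/2}<\kappa$, with $\kappa$ as in Appendix \ref{app:known}. Since $A\in L^n_{loc}$ and $F_A\in L^{n/2}_{loc}$, we have $\p_jA_k-\p_kA_j\in L^{n/2}_{loc}$. The mollifications $A^\eps$ therefore satisfy $A^\eps\to A$ in $L^n(B)$ and $F_{A^\eps}\to F_A$ in $L^{n/2}(B)$.

Uhlenbeck's theorem gives unitary $Q^\eps$ and divergence free $\tilde A^\eps$, bounded in $W^{1,n/2}(B)$, with $\nabla Q^\eps=i(A^\eps Q^\eps-Q^\eps\tilde A^\eps)$. So $Q^\eps$ is bounded in $W^{1,n}(B)$. Along a subsequence we obtain $Q\in W^{1,n}(B,U(m))$ such that
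\[
\tilde A=Q^{-1}AQ+iQ^{-1}\nabla Q\in W^{1,n/2}(B),\qquad\dv\tilde A=0 .
\]
Multiplication by $Q^{\pm1}$ preserves $H^1(B)$, so we may change gauge in the weak form of \eqref{mag}. The function $\tilde u=Q^{-1}u$ has $|\tilde u|=|u|$ and solves
\[
\Delta\tilde u=2i\tilde A\cdot\nabla\tilde u+\Big(\sum_j\tilde A_j^2+Q^{-1}VQ\Big)\tilde u .
\]
The coefficient of $\tilde u$ is in $L^{n/2}(B)$. For $n=3,4$ the function $|\tilde A|\in L^n$ is admissible. For $5\le n\le8$ we use $|\zeta\tilde A|\le C I_1|\nabla(\zeta\tilde A)|$, valid for $\zeta\in C_c^\infty(B)$. Step 2 with $q=n/2\le4$ shows that $|\tilde A|$ is again admissible.

By Step 1, if $u$ vanishes to infinite order at a point of $B$, then $u=0$ in $B$. Such balls cover the connected set $\Omega$, and the theorem follows.\fin

\section{The Counterexamples}

Theorems \ref{main}(ii) and \ref{drift}(ii) follow from a single construction.

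\begin{Th}\label{example}
Let $n\ge5$. There are $u\in C^\infty(\R^n,\C)$ and real $A$, $V$, smooth outside $0$ and supported in $B_1$, with the following properties.
\begin{itemize}
\item[(a)] Equation \eqref{mag} holds. All derivatives of $u$ vanish at $0$, but $u$ vanishes on no neighborhood of $0$.
\item[(b)] $A\in L^n$ and $\dv A,\,V\in L^{n/2}$. If $n\ge9$, also $\nabla A\in L^{n/2}$. All these norms can be made arbitrarily small.
\item[(c)] For each $4<q<n$ there is $0\le g\in L^q$ with $|A|\le I_{n/q-1}\,g$.\hfill$\Box$
\end{itemize}
\end{Th}

For Theorem \ref{drift}(ii), note that $|\Delta u|\le2|A||\nabla u|+(|V|+|\dv A|+|A|^2)|u|$.

We write $x=(z,y)\in\C\times\R^{n-2}$ and $z=se^{i\theta}$. For real $A$,
\be\label{current}
\im\big(\bar u\,(\nabla-iA)^2u\big)=\im(\bar u\Delta u)-\dv(|u|^2A).
\ee
So the quotient $V=(\nabla-iA)^2u/u$ is real as soon as the right side vanishes. We will make $u$ harmonic, and $A$ zero, near all zeros of $u$ other than the origin.

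\subsection{Construction of a Block}

Let
\[
\Pi_k=\{1/4<s<4,\ |y|<2k^{-1/2}\},\qquad|\Pi_k|=C_nk^{-(n-2)/2}.
\]

\begin{Lm}\label{block}
For every large integer $k$ there is $u_k\in C^\infty(\R^n)$ such that:
\begin{itemize}
\item[(i)] $u_k=O(|x|^{k+2})$ at $0$, and $u_k-z^k\to0$ at infinity.
\item[(ii)] The set $O_k=\Pi_k\cap\{u_k\ne0\}$ is connected, and $\Delta u_k\in C_c^\infty(O_k)$.
\item[(iii)] $\int\bar z^j\Delta u_k=0$ for $0\le j<k$, and $\beta_k:=\int\bar z^k\Delta u_k$ is real.
\item[(iv)] $(\nabla-iA_k)^2u_k=V_ku_k$ for some real $A_k,V_k\in C_c^\infty(O_k)$. With $C$ independent of $k$,
\be\label{bounds}
|A_k|+|\dv A_k|+|V_k|\le C,\qquad|\nabla A_k|\le Ck^{1/2}.
\ee
\end{itemize}
\end{Lm}

\pf{Proof of Lemma \ref{block}.} We look for $u_k=z^kw(s,y)$. Then $\Delta u_k=z^kLw$, where
\[
L=\p_s^2+\frac{2k+1}s\,\p_s+\Delta_y
\]
is the Laplacian of $\R^{2k+2}\times\R^{n-2}\ni(X,y)$ acting on functions of $s=|X|$ and $y$. Put $Y=k^{1/2}y$. We call a family of functions \emph{tame} if each of its derivatives in $(s,Y)$, including the one of order zero, is bounded on $\{s\le4\}$ uniformly in $k$.

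\pf{Step 1. The function $w$.} Fix a nonzero $\varphi\ge0$ in $C_c^\infty((1/4,1))$. Fix a nonzero smooth $\eta\ge0$ on $\R^{n-2}$, radial about $(1,1,0,\dots,0)$ and supported within distance $1/2$ of this point. Let $\eta_+$ and $\eta_-$ be its extensions from the quadrant $Y_1,Y_2>0$ which are, respectively, even and odd in each of $Y_1$ and $Y_2$. Both are invariant under $Y\mapsto-Y$. Their common support $K$ is a compact subset of $\{Y_1Y_2\ne0,\ |Y|<2\}$. By the reflection formula for the heat kernel, $e^{t\Delta}\eta_-$ has the sign of $Y_1Y_2$ for $t>0$.

Let $g_\pm$ be the decaying solutions of $-Lg_\pm=k\,\varphi(s^2)\,\eta_\pm(Y)$ in $\R^{2k+n}$. Writing $(-L)^{-1}=\int_0^\infty e^{tL}dt$ and replacing $t$ by $t/k$, we find
\be\label{heat}
g_\pm=\int_0^\infty\varphi_k(t,s)\,(e^{t\Delta}\eta_\pm)(Y)\,dt,\qquad\varphi_k(t,s)=\mathbb E\,\varphi\big(|se_1+\sqrt{2t/k}\;\Xi|^2\big),
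\ee
where $\Xi$ is a standard Gaussian vector in $\R^{2k+2}$. Note that $\varphi_k>0$ for $t>0$.

Differentiation under the expectation gives $|\p_s^j\varphi_k|\le C_j$. Every derivative of $e^{t\Delta}\eta_\pm$ is uniformly $O((1+t)^{-(n-2)/2})$, which is integrable in $t$ because $n\ge5$. So $g_\pm$ are tame. By the law of large numbers, $\varphi_k(t,s)\to\varphi(s^2+4t)$ for each $t$, uniformly for $s\le4$. By dominated convergence,
\[
g_\pm\to g_\pm^\infty:=\int_0^\infty\varphi(s^2+4t)\,(e^{t\Delta}\eta_\pm)(Y)\,dt\qquad\text{uniformly in }s\le4,\ Y\in\R^{n-2}.
\]
In particular $g_+(0)\to g_+^\infty(0)>0$. We set
\[
w=1-\frac{g_+}{g_+(0)}+ig_-,\qquad f=\varphi(s^2)\Big(\frac{\eta_+}{g_+(0)}-i\eta_-\Big).
\]
Then $Lw=kf$, and $w$ and $f$ are tame. The reflection $Y_1\mapsto-Y_1$ turns them into their complex conjugates.

As a function on $\R^n$, $w$ is smooth and even and vanishes at $0$, so $w=O(|x|^2)$. At infinity, $w-1=O(|x|^{2-n-2k})$. This proves (i). Property (iii) follows from $\Delta u_k=kz^kf$, by integration in $\theta$ and the oddness of $\im f$.

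\pf{Step 2. The zeros of $w$.} Let $w^\infty$ be the limit of $w$, and let $Y_1Y_2\ne0$. If $\varphi(s^2+4t)=0$ for all $t>0$, then $w^\infty(s,Y)=1$. Otherwise $\im w^\infty(s,Y)\ne0$. Moreover $w^\infty=1$ for $s\ge1$ and every $Y$. By compactness and uniform convergence there is $c_1>0$ such that, for large $k$,
\be\label{lower}
|w|\ge c_1\qquad\text{on }\ \{s\le3,\ Y\in K\}\cup\{2\le s\le3\}.
\ee
In particular $\Delta u_k\in C_c^\infty(O_k)$.

By \eqref{heat}, $\im w\ne0$ whenever $y_1y_2\ne0$. So $O_k$ contains the four connected pieces of $\Pi_k\cap\{y_1y_2\ne0\}$, whose union is dense in $\Pi_k$. By \eqref{lower} it also contains the connected set $\Pi_k\cap\{2<s<3\}$, which meets all four. This proves (ii).

\pf{Step 3. The potentials.} We have $\im(\bar u_k\Delta u_k)=ks^{2k}h$, where $h=\im(\bar wf)$ is tame and odd in $Y_1$. Define
\[
J(s,Y)=ks\int_0^1h(\sigma s,Y)\,\sigma^{2k+1}d\sigma,\qquad\text{so that}\qquad s^{-1}\p_s(s^{2k+1}J)=ks^{2k}h .
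\]
Since $k\int_0^1\sigma^{2k+1}d\sigma<1$, the function $J$ is tame. It is odd in $Y_1$, and it vanishes unless $s\ge1/2$ and $Y\in K$.

Let $\chi(s)$ be smooth, equal to $1$ for $s\le2$ and to $0$ for $s\ge3$. In terms of the unit coordinate vectors, set $A_k=A^\theta e_\theta+A^se_s+A^ye_{y_1}$, where
\[
A^\theta=-\frac s2\re\frac fw,\qquad A^s=\frac{\chi J}{|w|^2},\qquad A^y=-\frac{\chi'}{k^{1/2}|w|^2}\int_{-\infty}^{Y_1}J\,dY_1 .
\]
By oddness, the last integral vanishes for $Y$ outside the convex hull of $K$. By \eqref{lower}, the functions $A^\theta$, $A^s$ and $k^{1/2}A^y$ are therefore tame and compactly supported in $O_k$. They do not depend on $\theta$. This gives the bounds in \eqref{bounds} for $A_k$, for $\nabla A_k$, and for $\dv A_k=s^{-1}\p_s(sA^s)+k^{1/2}\p_{Y_1}A^y$.

Since $\chi=1$ on $\supp h$,
\[
\dv(|u_k|^2A_k)=s^{-1}\p_s(s^{2k+1}\chi J)-s^{2k}\chi'J=ks^{2k}h .
\]
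By \eqref{current}, the function $V_k=(\nabla-iA_k)^2u_k/u_k\in C_c^\infty(O_k)$ is real. Taking real parts in its definition, we obtain
\[
V_k=k\re\frac fw+\frac{2k}sA^\theta+2\im\frac{A^s\,\p_sw+k^{1/2}A^y\,\p_{Y_1}w}{w}-|A_k|^2 .
\]
The first two terms cancel by the choice of $A^\theta$. The others are bounded uniformly in $k$. This proves (iv).\fin

The block is stable under perturbations that create no net current. For each $k$, fix a closed ball $D_k\subset O_k$ and put $K_k=D_k\cup\supp\Delta u_k\cup\supp A_k$.

\begin{Lm}\label{stable}
There is $\delta_k\in(0,1)$ with the following property. Let $\tilde u$ be smooth, harmonic in $\Pi_k\setminus K_k$, and such that
\[
\|\tilde u-u_k\|_{C^3(B_5)}\le\delta_k,\qquad\int_{\Pi_k}\im(\bar{\tilde u}\,\Delta\tilde u)=0 .
\]
Then $\tilde u$ has no zero in $K_k$, and $(\nabla-i\tilde A_k)^2\tilde u=\tilde V_k\tilde u$ in $\Pi_k$ for some real $\tilde A_k,\tilde V_k\in C_c^\infty(\Pi_k)$. These satisfy \eqref{bounds} with a constant independent of $k$.
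\end{Lm}

\pf{Proof of Lemma \ref{stable}.} On $\Pi_k$ let $\sigma=\im(\bar{\tilde u}\Delta\tilde u)-\dv(|\tilde u|^2A_k)$. It is supported in $K_k$ and has integral zero. It vanishes for $\tilde u=u_k$, so $\|\sigma\|_{C^1}\le C_k\delta_k$.

Since $O_k$ is connected, Lemma \ref{div} gives a real field $Z$ with $\dv Z=\sigma$ and $\|Z\|_{C^1}\le C_k\delta_k$. It is supported in a fixed compact set $K_k'$ with $K_k\subset K_k'\subset O_k$. For small $\delta_k$ we have $|\tilde u|\ge\frac12\min_{K'_k}|u_k|>0$ on $K_k'$. Put
\[
\tilde A_k=A_k+Z/|\tilde u|^2,\qquad\tilde V_k=(\nabla-i\tilde A_k)^2\tilde u/\tilde u,
\]
both taken to be zero outside $K_k'$. By \eqref{current}, $\tilde V_k$ is real. Finally, $\|\tilde A_k-A_k\|_{C^1}+\|\tilde V_k-V_k\|_\infty\le C_k\delta_k\le1$ for small $\delta_k$.\fin

\subsection{Gluing the Blocks}

\pf{Proof of Theorem \ref{example}.} Let $\Nw$ be the Newton potential on $\R^n$, normalized by $\Delta\Nw f=f$. Let $T_j$ denote the Taylor polynomial of order $j$ at $0$. By Lemma \ref{block}(i) and Liouville's theorem, $u_k=z^k+\Nw\Delta u_k$.

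\pf{Step 1. The induction.} Fix a large $k_0$ and put $U_{k_0}=z^{k_0}$. We construct smooth functions $U_k$ on $\R^n$, harmonic near $0$, with $U_k=z^k+O(|x|^{k+1})$. Suppose that $U_{k_0},\dots,U_k$ are known. As $r\to0$,
\[
h_{j,r}(x):=r^{-j}U_j(rx)\to z^j\qquad\text{in }C^\infty_{loc},\qquad k_0\le j\le k .
\]
Set $h_{j,0}=z^j$. For $f\in C_c^\infty(\Pi_k)$ and $r\ge0$ define
\[
\mathcal M_rf=\Big(T_{k+1}\Nw f,\ \Big(\int\overline{h_{j,r}}\,f\Big)_{k_0\le j\le k}\Big).
\]
The first entry lies in the space of harmonic polynomials of degree $\le k+1$.

Expand the Newton kernel in an orthonormal basis of real homogeneous harmonic polynomials $H$. The coefficient of $H$ in $T_{k+1}\Nw f$ is a nonzero multiple of $\int|x|^{2-n-2\deg H}Hf$. The functions $|x|^{2-n-2\deg H}H$ have negative homogeneity. Together with the $\bar z^j$ they form a linearly independent family of real analytic functions on $\R^n\setminus\{0\}$, and hence on $D_k$. So $\mathcal M_0$ is bijective from some finite dimensional space $\mathcal E$ of smooth functions supported in $D_k$ onto its target. The same then holds for $\mathcal M_r$ with $r$ small.

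By Lemma \ref{block}, $\mathcal M_0\Delta u_k=(-z^k,0,\dots,0,\beta_k)$. Therefore there is $f_r\in\Delta u_k+\mathcal E$, with $f_r\to\Delta u_k$ as $r\to0$, such that
\be\label{moments}
\mathcal M_rf_r=\big(rz^{k+1}-T_{k+1}h_{k,r},\ 0,\dots,0,\ \beta_k\big).
\ee
For a small $r=r_k$, to be chosen, we put
\[
F_k(x)=r^{k-2}f_r(x/r),\qquad U_{k+1}=U_k+\Nw F_k .
\]
Then $r^{-k}U_{k+1}(r\,\cdot)=h_{k,r}+\Nw f_r$. So \eqref{moments} gives $U_{k+1}=z^{k+1}+O(|x|^{k+2})$, and also
\be\label{real}
\im\int\overline{U_j}\,F_k=0\qquad(k_0\le j\le k).
\ee

As $r\to0$ we have $h_{k,r}+\Nw f_r\to u_k$ in $C^\infty_{loc}$. Moreover $\Nw F_k=r^k(\Nw f_r)(\cdot/r)\to0$ in $C^{k-1}(\R^n)$. We may thus choose $r_k<r_{k-1}/100$, where $r_{k_0-1}=1$, so that
\be\label{choice}
\begin{aligned}
&\|r_k^{-k}U_{k+1}(r_k\,\cdot)-u_k\|_{C^3(B_5)}\le\delta_k/2,\\
&\|\Nw F_k\|_{C^{k-1}(\R^n)}\le2^{-k}\min\big(\{1\}\cup\{\delta_jr_j^{\,j}:k_0\le j<k\}\big).
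\end{aligned}
\ee

\pf{Step 2. The limit.} By \eqref{choice}, $U_k$ converges in $C^\infty_{loc}(\R^n)$ to a function $u$, all of whose derivatives vanish at $0$. We have $\Delta u=\sum_kF_k$, where $F_k$ is supported in $r_kK_k$, and the sets $r_k\Pi_k\subset B_1$ are disjoint. The functions $\tilde u_k=r_k^{-k}u(r_k\,\cdot)$ satisfy $\|\tilde u_k-u_k\|_{C^3(B_5)}\le\delta_k$.

We check that $\im\int\bar uF_k=0$. Write $u=U_k+\Nw F_k+\sum_{l>k}\Nw F_l$. The first term contributes a real number by \eqref{real}. So does the second, because $\Nw$ has a real symmetric kernel. For $l>k$,
\[
\int\overline{\Nw F_l}\,F_k=\int\overline{F_l}\,\Nw F_k=\int\overline{F_l}\,(U_{k+1}-U_k),
\]
which is real by \eqref{real} with $l$ in place of $k$.

Hence Lemma \ref{stable} applies to every $\tilde u_k$. We define
\[
A(x)=\sum_{k\ge k_0}r_k^{-1}\tilde A_k(x/r_k),\qquad V(x)=\sum_{k\ge k_0}r_k^{-2}\tilde V_k(x/r_k).
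\]
Then \eqref{mag} holds on $\R^n\setminus\{0\}$. It holds weakly across $0$, since $u$ is smooth and flat there, $|A|\le C|x|^{-1}$ and $|V|\le C|x|^{-2}$. As $u\ne0$ on each $r_kK_k$, we have proved (a).

\pf{Step 3. The norms.} By scale invariance and \eqref{bounds},
\[
\int\Big(|A|^n+|\dv A|^{n/2}+|V|^{n/2}\Big)\le C\sum_{k\ge k_0}k^{1-n/2},\qquad\int|\nabla A|^{n/2}\le C\sum_{k\ge k_0}k^{1-n/4}.
\]
The first series converges for $n\ge5$ and the second for $n\ge9$. In these ranges the sums tend to $0$ as $k_0\to\infty$. This proves (b).

Let $4<q<n$ and $\alpha=n/q-1$. The set $\Pi_k$ contains a fixed fraction of the ball of radius $k^{-1/2}$ about each of its points. So $I_\alpha\mathbf 1_{\Pi_k}\ge c\,k^{-\alpha/2}$ on $\Pi_k$. It follows that $|A|\le I_\alpha g$ for
\[
g=C\sum_kr_k^{-n/q}\,k^{\alpha/2}\,\mathbf 1_{r_k\Pi_k}.
\]
Finally $\int g^q\le C\sum_kk^{(n-q)/2-(n-2)/2}=C\sum_kk^{1-q/2}$, which is finite because $q>4$. This proves (c).\fin

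\section{Perspectives for Related Operators}

Two questions are left open. In Theorem \ref{example} the electric potential is of lower order than the magnetic term, but it is not zero. We do not know whether one can take $V=0$. Also, Proposition \ref{local}(b) relies on the spectral gaps of the round sphere. It would be interesting to extend Theorem \ref{main}(i) to the Lipschitz metrics allowed in \cite{KT}.

\appendix

\section{Spherical Harmonics and Coulomb Gauges}\label{app:known}

We state the two results from the literature on which the proofs rely.

\subsection{Sogge's Estimates}

Let $H$ be a spherical harmonic of degree $j$ on $S^{n-1}$, $n\ge3$. For all $\omega\in S^{n-1}$ and $r>0$,
\be\label{sogge}
\|H\|^2_{L^{2n/(n-2)}}\le C_n(1+j)^{1-2/n}\|H\|_2^2,\qquad\int_{B(\omega,r)}|H|^2\le C_n\,r\,\|H\|_2^2 .
\ee
The first bound is from \cite{So1}. The second is \cite[(4.1)]{So2} for $(1+j)^{-1}\lesssim r\le\pi$, and it is trivial for larger $r$. For smaller $r$ it follows from the classical bound $\|H\|_\infty^2\le C_n(1+j)^{n-2}\|H\|_2^2$.

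\subsection{Uhlenbeck's Theorem}

There is $\kappa=\kappa(n,m)>0$ with the following property \cite[Theorem 1.3]{Uh}. Let $A$ be smooth and Hermitian on a closed ball $B\subset\R^n$, with $\|F_A\|_{L^{n/2}(B)}\le\kappa$. Then there is $Q\in W^{2,n/2}(B,U(m))$ such that $\tilde A=Q^{-1}AQ+iQ^{-1}\nabla Q$ satisfies
\[
\dv\tilde A=0,\qquad\|\tilde A\|_{W^{1,n/2}(B)}\le C(n,m,B)\,\|F_A\|_{L^{n/2}(B)} .
\]

\section{A Result on the Divergence Equation}

The following standard fact was used in Lemma \ref{stable}.

\begin{Lm}\label{div}
Let $O\subset\R^n$ be open and connected, and let $K\subset O$ be compact. There are a compact set $K'\subset O$ and a constant $C$ with the following property. Every real smooth $\sigma$ supported in $K$ with $\int\sigma=0$ equals $\dv Z$, for a real smooth field $Z$ supported in $K'$ with $\|Z\|_{C^1}\le C\|\sigma\|_{C^1}$.
\end{Lm}

\pf{Proof of Lemma \ref{div}.} Cover $K$ by finitely many open cubes with connected union and with closures in $O$. Split $\sigma$ by a partition of unity. Move the integrals of the pieces along chains of cubes, using fixed bump functions in the overlaps. This reduces the problem to a function of integral zero supported in one cube.

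There, choose a bump function $\zeta_j$ of integral $1$ on the $j$-th edge, and put
\[
\sigma_0=\sigma,\qquad\sigma_j=\zeta_1(x_1)\cdots\zeta_j(x_j)\int\sigma\,dx_1\cdots dx_j .
\]
Then $\sigma_n=0$. The field with components $Z_j=\int_{-\infty}^{x_j}(\sigma_{j-1}-\sigma_j)\,dx_j$ is supported in the cube and has the required properties.\fin

\begin{thebibliography}{99}

\bibitem{AZ} N. Arrizabalaga and M. Zubeldia, {\it Unique continuation for the magnetic Schr\"odinger operator with singular potentials}, Proc. Amer. Math. Soc. 143 (2015), 3487--3503.

\bibitem{FFT} V. Felli, A. Ferrero and S. Terracini, {\it Asymptotic behavior of solutions to Schr\"odinger equations near an isolated singularity of the electromagnetic potential}, J. Eur. Math. Soc. 13 (2011), 119--174.

\bibitem{Ga} L. Garrigue, {\it Unique continuation for many-body Schr\"odinger operators and the Hohenberg--Kohn theorem. II. The Pauli Hamiltonian}, Doc. Math. 25 (2020), 869--898.

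\bibitem{Ha} B. Haberman, {\it Uniqueness in Calder\'on's problem for conductivities with unbounded gradient}, Comm. Math. Phys. 340 (2015), 639--659.

\bibitem{HT} B. Haberman and D. Tataru, {\it Uniqueness in Calder\'on's problem with Lipschitz conductivities}, Duke Math. J. 162 (2013), 497--516.

\bibitem{Je} D. Jerison, {\it Carleman inequalities for the Dirac and Laplace operators and unique continuation}, Adv. Math. 62 (1986), 118--134.

\bibitem{JK} D. Jerison and C. E. Kenig, {\it Unique continuation and absence of positive eigenvalues for Schr\"odinger operators}, Ann. of Math. 121 (1985), 463--494.

\bibitem{KT} H. Koch and D. Tataru, {\it Carleman estimates and unique continuation for second-order elliptic equations with nonsmooth coefficients}, Comm. Pure Appl. Math. 54 (2001), 339--360.

\bibitem{Ku} K. Kurata, {\it A unique continuation theorem for the Schr\"odinger equation with singular magnetic field}, Proc. Amer. Math. Soc. 125 (1997), 853--860.

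\bibitem{So1} C. D. Sogge, {\it Oscillatory integrals and spherical harmonics}, Duke Math. J. 53 (1986), 43--65.

\bibitem{So2} C. D. Sogge, {\it Localized $L^p$-estimates of eigenfunctions: a note on an article of Hezari and Rivi\`ere}, Adv. Math. 289 (2016), 384--396.

\bibitem{Uh} K. Uhlenbeck, {\it Connections with $L^p$ bounds on curvature}, Comm. Math. Phys. 83 (1982), 31--42.

\bibitem{Wo1} T. Wolff, {\it Unique continuation for $|\Delta u|\le V|\nabla u|$ and related problems}, Rev. Mat. Iberoamericana 6 (1990), 155--200.

\bibitem{Wo2} T. Wolff, {\it A property of measures in $\R^N$ and an application to unique continuation}, Geom. Funct. Anal. 2 (1992), 225--284.

\bibitem{Wo3} T. Wolff, {\it A counterexample in a unique continuation problem}, Comm. Anal. Geom. 2 (1994), 79--102.

\bibitem{YZZ} B. Yin, F. Zhang and J. Zhang, {\it Carleman estimates for critical electromagnetic Schr\"odinger operators on conic manifolds}, arXiv:2610.09721.

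\end{thebibliography}

\end{document}
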